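\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thmstar}{Theorem}
\renewcommand{\thethmstar}{\Alph{thmstar}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Adm}{\operatorname{Adm}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
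\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\actson}{\curvearrowright}

\title{Entropy and the classification of type III\\ Bernoulli crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $P$ be an amenable factor with an almost periodic state $\phi$. For $\Lambda=\F_n\times\F_m$, we prove that the group, Connes's Sd-invariant and the von Neumann entropy of $\phi$ form a complete set of invariants for the factors $(P,\phi)^\Lambda\rtimes\Lambda$. When the entropy is infinite, the first two invariants suffice, for all icc hyperbolic groups and many others. These results follow from noncommutative versions of Ornstein's isomorphism theorem and of Bowen's theorem on the invariance of entropy. They answer two questions of Vaes and Verraedt for a large class of groups.
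\end{abstract}

\section{Introduction}

Deformation/rigidity theory often reduces the isomorphism problem for crossed product factors to a conjugacy problem for group actions. For classical Bernoulli shifts, this second problem is governed by entropy. Bases of equal entropy give conjugate shifts \cite{Or70,OW87,Se18}, and entropy is a conjugacy invariant when the group is sofic \cite{Bo10a,Bo10b}. In this article, we solve the conjugacy problem for the noncommutative Bernoulli actions of a large class of groups. This leads to explicit classifications of the Bernoulli crossed products introduced by Connes \cite{Co74}.

By a \emph{base}, we mean an amenable factor $P\neq\C$ together with a normal faithful almost periodic state $\phi$. A countably infinite group $\Lambda$ acts on the tensor product $(P,\phi)^\Lambda$ by translating the indices. We use two invariants of a base. The first is the group $\Gamma(P,\phi)\subset\R_{>0}$ generated by the eigenvalues of the modular operator. For nonamenable $\Lambda$, it is the Sd-invariant of $P^\Lambda\rtimes\Lambda$. The second is the entropy
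\[
H(\phi)=\begin{cases}-\Tr(D\log D)&\text{if $P$ is of type I and $\phi=\Tr(D\,\cdot\,)$,}\\ +\infty&\text{if $P$ is not of type I.}\end{cases}
\]

Vaes and Verraedt \cite{VV15} studied these factors for icc groups in a class $\cC$. This class is closed under extensions, and contains the nonelementary hyperbolic groups and the nonamenable free products. When $\Lambda$ is a free product of an infinite amenable group and a nontrivial group, they proved that $\Lambda$ and $\Gamma(P,\phi)$ are complete invariants. When $\Lambda$ is a direct product of two icc groups in $\cC$, they proved that the factor remembers the Bernoulli action up to conjugacy. They suggested that conjugacy might amount to equality of $\Gamma(P,\phi)$ and of $H(\phi)$, and left both implications open. One of them was open already for $\Lambda=\Z$.

We prove both implications for the following groups. A group $\Sigma$ is \emph{normally poly-free} if it has a finite chain $\{e\}=\Sigma_0<\dots<\Sigma_m=\Sigma$ of normal subgroups whose successive quotients are free, of any rank. We denote by $\cE$ the class of countable groups that have a co-amenable normally poly-free subgroup. It is closed under direct products. It contains all amenable groups, free groups, surface groups and cubulated hyperbolic groups; see Section~\ref{sec.poly}.

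\begin{thmstar}\label{thm.A}
For $i=0,1$, let $(P_i,\phi_i)$ be a base and let $\Lambda_i$ be a direct product of two icc groups in $\cC\cap\cE$, for instance of two nonabelian free groups. The factors $(P_i,\phi_i)^{\Lambda_i}\rtimes\Lambda_i$ are isomorphic if and only if
\[
\Lambda_0\cong\Lambda_1,\qquad \Gamma(P_0,\phi_0)=\Gamma(P_1,\phi_1)\qquad\text{and}\qquad H(\phi_0)=H(\phi_1).
\]
\end{thmstar}

For example, consider the type I bases with eigenvalue lists
\[
(\tfrac12,\tfrac14,\tfrac14),\qquad(\tfrac12,\tfrac14,\tfrac1{16},\tfrac1{16},\tfrac1{16},\tfrac1{16}),\qquad(2^{-n})_{n\geq1}.
\]
For $\Lambda=\F_2$, all three give the same factor of type $\mathrm{III}_{1/2}$, by \cite{VV15}. For $\Lambda=\F_2\times\F_2$, the last two give the same factor and the first gives a different one. Theorem~\ref{thm.A} also has content in the tracial case: the $\mathrm{II}_1$ factors $M_n(\C)^{\F_2\times\F_2}\rtimes(\F_2\times\F_2)$, $n\geq2$, are pairwise nonisomorphic.

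In infinite entropy, the main theorem of \cite{VV15} holds without any free product decomposition. The next result applies to every base that is not of type I, and to every icc hyperbolic group, including those with property (T).

\begin{thmstar}\label{thm.B}
For $i=0,1$, let $(P_i,\phi_i)$ be a base with $H(\phi_i)=\infty$, and let $\Lambda_i$ be an icc group in $\cC$ that has an infinite amenable subgroup. The factors $(P_i,\phi_i)^{\Lambda_i}\rtimes\Lambda_i$ are isomorphic if and only if $\Lambda_0\cong\Lambda_1$ and $\Gamma(P_0,\phi_0)=\Gamma(P_1,\phi_1)$.
\end{thmstar}

Theorem~\ref{thm.A} shows that the assumption on the entropy cannot be dropped here. Both theorems rest on the following classification of the actions themselves.

\begin{thmstar}\label{thm.C}
Let $\Lambda$ be a countably infinite group and let $(P_0,\phi_0)$, $(P_1,\phi_1)$ be bases. Consider the following statements.
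\begin{enumerate}
\item[(i)] $\Gamma(P_0,\phi_0)=\Gamma(P_1,\phi_1)$ and $H(\phi_0)=H(\phi_1)$.
\item[(ii)] The Bernoulli actions $\Lambda\actson(P_i,\phi_i)^\Lambda$ are conjugate.
\end{enumerate}
If $\Lambda$ has an infinite amenable subgroup, then (i) implies (ii). If $\Lambda\in\cE$, the two statements are equivalent.
\end{thmstar}

The closest earlier result is the recent theorem of Nicoara and Popa \cite{NP26}. For $\Lambda=\Z$ and finite dimensional bases, they prove that the restrictions of the shifts to the centralizers of the product states are classified by entropy, thus solving the problem left open by Connes and St{\o}rmer \cite{CS75}. Their conjugacy preserves the canonical Cartan subalgebras and needs no assumption on $\Gamma(P,\phi)$, so their theorem is not contained in ours. However, it is defined only on the centralizer and, as they point out, cannot be induced to larger groups. Theorem~\ref{thm.C} provides a conjugacy of the whole factor, which can be co-induced, and it allows all bases. Our method is different from theirs.

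The invariance of entropy goes back to \cite{CS75,CNT87} for $\Lambda=\Z$. We know of no earlier case with $\Lambda$ nonamenable. In another direction, Verraedt \cite{Ve15} extended the reduction from isomorphism to conjugacy to states that are not almost periodic. We do not treat such states.

Our results stop short of a classification for all groups. We do not know whether (ii) implies (i) for every sofic group, nor whether (i) implies (ii) for infinite groups without infinite amenable subgroups.

The isomorphism part is proved in Section~\ref{section.iso} by a Baire category argument. It follows the spirit of the proof of Ornstein's theorem by Burton and Rothstein \cite{BR77}, with joinings replaced by limits of factorizable Markov maps in the sense of \cite{AD06}. Its ingredients are versions of familiar tools: extraction of uniform randomness from type classes \cite{El72}, conversion of states in the presence of a heat bath \cite{BHORS13}, and markers \cite{KS79}.

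For the non-isomorphism part, the obstacle is that two tensor decompositions of a factor need not commute. In Section~\ref{section.noniso}, we let one of them act on the left and the other on the right of the standard Hilbert space. This device was used in \cite{RWW22} for the index of quantum cellular automata. Strong subadditivity then gives an invariant polymatroid with two bases, and in Section~\ref{sec.poly} we prove that such bases have the same size. We use the functional behind Bowen's $f$-invariant \cite{Bo10a}, together with entropy along invariant random orders as in \cite{Ki75,Se16,AMR18}. The key point is that, on a free group, the order given by a tree-indexed Gaussian random walk is optimal. This choice was suggested by spatial coupling in coding theory \cite{KRU11}.

\section{Preliminaries and notations}

Von Neumann algebras have separable predual. In Sections 2 and 3, each of them carries a normal faithful state, tensor products are taken with respect to these states, and isomorphisms preserve them. On $(N,\psi)$, we write $\langle x,y\rangle=\psi(y^*x)$ and $\|x\|_2=\langle x,x\rangle^{1/2}$. For $a\in N$, we denote by $a_l\in N^L$ the copy of $a$ in position $l$. The algebra $M_k=M_k(\C)$ carries its trace. All Bernoulli actions are denoted by $\alpha$.

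\subsection{Almost periodic states and entropy}

Let $(P,\phi)$ be a base. Denote by $P_{\phi,\lambda}$ the space of $x\in P$ with $\sigma_t^\phi(x)=\lambda^{it}x$ for all $t$. These \emph{eigenoperators} span a dense $*$-subalgebra and satisfy $\phi(xx^*)=\lambda\phi(x^*x)$. Each $P_{\phi,\lambda}$ is closed under taking polar parts, and $P_\phi=P_{\phi,1}$ is the centralizer. An \emph{invariant matrix algebra} in $P$ is the span of a finite system of matrix units $(e_{st})_{s,t\in S}$ consisting of eigenoperators. It need not contain $1$. Its \emph{weights} are $p_s=\phi(e_{ss})$, and we put $p(S)=\sum_{s\in S}p_s$.

\begin{lemma}\label{lem.matrix}
If $h<H(\phi)$, there are finitely many mutually orthogonal invariant matrix algebras in $P$, with weights $(p_s)_{s\in S_i}$, such that $\sum_i\sum_{s\in S_i}p_s\log(p(S_i)/p_s)>h$.
\end{lemma}

\begin{proof}
If $P$ is of type I, take one large finite dimensional corner. Assume that $P$ is not of type I. We claim that below every nonzero projection of $P_\phi$, there is an invariant matrix algebra with $p_s\leq\frac23p(S)$ for all $s$.

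The claim implies the lemma. Given such matrix units $e_{st}$, apply the claim below $e_{11}$ to get matrix units $f_{uv}$. The normalized weights of the matrix units $e_{s1}f_{uv}e_{1t}$ are products of the normalized weights of the two systems. Iterating, we can achieve $p_s\leq(2/3)^mp(S)$ for any given $m$. In a maximal orthogonal family of such algebras, the units add up to $1$. The sum in the lemma is then at least $m\log(3/2)$, and we pass to a finite subfamily.

To prove the claim, replace $P$ by the given corner. If $P_\phi$ is not abelian, it contains a copy of $M_2$ and we are done. So assume that $P_\phi$ is abelian. For $\lambda<1$, choose a maximal partial isometry $v_\lambda\in P_{\phi,\lambda}$, with left and right supports $l_\lambda,r_\lambda$. Let $x\in P_{\phi,\lambda}$. By maximality, $(1-l_\lambda)x(1-r_\lambda)=0$. The element $(1-l_\lambda)xv_\lambda^*$ lies in $P_\phi$, so it commutes with $l_\lambda$ and must vanish. Hence $x=l_\lambda x$.

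Put $q=1-\bigvee_{\lambda<1}l_\lambda$. Then $qP_{\phi,\lambda}q=0$ for all $\lambda\neq1$, so that $qPq$ is abelian and $q=0$. Therefore $\sum_{\lambda<1}\lambda\phi(r_\lambda)=\sum_{\lambda<1}\phi(l_\lambda)\geq1$. Since the $r_\lambda$ commute, there are distinct $\lambda_1,\dots,\lambda_n<1$ with sum greater than $1/2$, and a nonzero projection $f\in P_\phi$ below all $r_{\lambda_i}$. Write $w_0=1$ and $w_i=v_{\lambda_i}$.

We can shrink $f$ so that $fw_i^*w_jf=0$ for all $i\neq j$. Indeed, let $w\in P_{\phi,\mu}$ with $\mu<1$, and suppose that $fwf$ has polar part $u\neq0$. Then $\phi(uu^*)<\phi(u^*u)$, so $f'=u^*u(1-uu^*)$ is a nonzero subprojection of $f$, and $f'wf'=0$. After this shrinking, the $w_ifw_j^*$ are matrix units with weights $\phi(f),\lambda_1\phi(f),\dots,\lambda_n\phi(f)$. This proves the claim.
\end{proof}

\subsection{The model factor and admissible maps}

Fix a countable subgroup $\Gamma<\R_{>0}$. Let $(\lambda_n)$ list each element of $\Gamma\cap(0,1]$ infinitely often. Let $(C,\omega)$ be the infinite tensor product of the $2\times2$ matrix algebras with density matrices $(1+\lambda_n)^{-1}\operatorname{diag}(1,\lambda_n)$. Denote by $C_n$ the product of the first $n$ factors. Note that $C\cong C\ot C\cong C^\N$. By \cite[Lemma 2.4 and Theorem 3.3]{VV15}, the centralizer $C_\omega$ is a $\mathrm{II}_1$ factor and
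\begin{equation}\label{eq.model}
(P,\phi)^\N\cong(C,\omega)\quad\text{for every base with }\Gamma(P,\phi)=\Gamma.
\end{equation}
We say that $N$ is \emph{absorbed} if $N\ot C\cong C$. This holds for the bases in \eqref{eq.model}, for $M_k$ and $C_n$, and for countable tensor products of absorbed factors.

\begin{definition}
Let $N_0,N_1$ be absorbed. A map $N_0\to N_1$ is \emph{admissible} if it is a pointwise weak limit of maps $x\mapsto(\id\ot\omega)\Psi(x\ot1)$, where $\Psi:N_0\ot C\to N_1\ot C$ is an isomorphism.
\end{definition}

Admissible maps are unital, completely positive and state preserving. We view them as contractions $L^2(N_0)\to L^2(N_1)$, and $\Phi^*$ denotes the Hilbert space adjoint. The set $\Adm(N_0,N_1)$ of admissible maps is compact and metrizable in the weak operator topology.

\begin{lemma}\label{lem.adm}
Let all the factors $(N_i,\psi_i)$ be absorbed.
\begin{enumerate}
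\item[(i)] Isomorphisms, the inclusion $N_0\to N_0\ot N_1$ and the slice map $N_0\ot N_1\to N_0$ are admissible. So are adjoints, compositions and countable tensor products of admissible maps.
\item[(ii)] Let $(P,\phi)$ be a base with $\Gamma(P,\phi)=\Gamma$. Every element of $\Adm(N_0,N_0)$ is a limit of maps $x\mapsto(\id\ot\phi^k)(u(x\ot1)u^*)$, where $k\in\N$ and $u$ is a unitary in the centralizer of $N_0\ot P^k$.
\item[(iii)] Let $\Phi_1,\dots,\Phi_m\in\Adm(N_0,N_1)$, and let $d_1,\dots,d_m$ be projections in the centralizer of $N_2$ with sum $1$. Then $x\mapsto\sum_j\Phi_j(x)\ot d_j$ is admissible.
\item[(iv)] Let $B\subset N_0$ be a finite direct sum of invariant matrix algebras. Let $\pi:B\to N_1$ be a $*$-homomorphism that intertwines the modular groups and satisfies $c\,\psi_0\leq\psi_1\circ\pi\leq\psi_0$ on $B_+$. Then there is a $\Phi\in\Adm(N_0,N_1)$ with $\|\Phi(x)\|_2^2\geq c\|x\|_2^2$ for all $x\in B$.
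\end{enumerate}
\end{lemma}

\begin{proof}
(i) The inclusion comes from an isomorphism $C\cong N_1\ot C$, and the slice map is its adjoint. Taking adjoints amounts to replacing $\Psi$ by $\Psi^{-1}$. For compositions and tensor products, use a separate copy of $C$ for each map. These operations pass to weak limits, one variable at a time in the case of composition.

For the other parts, let $B$ be as in (iv), with matrix units $e^j_{st}$. Let $\pi,\pi':B\to C$ be $*$-homomorphisms that intertwine the modular groups, with $\omega\circ\pi\leq\omega\circ\pi'$. Choose $v_j\in C_\omega$ with $v_jv_j^*=\pi(e^j_{11})$ and $v_j^*v_j\leq\pi'(e^j_{11})$. The partial isometry $\sum_{j,s}\pi(e^j_{s1})v_j\pi'(e^j_{1s})$ lies in $C_\omega$, so it extends to a unitary $u\in C_\omega$. We get
\begin{equation}\label{eq.conj}
\pi(1_B)\,u\pi'(x)u^*=\pi(x)\quad\text{for all }x\in B.
\end{equation}
Taking $B=C_n$, we see that every automorphism of $C$ is a pointwise $\|\cdot\|_2$-limit of maps $\Ad u$ with $u\in C_\omega$. The same then holds for $N_i\ot C$.

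(ii) Use the last statement and write $C=P^\N$. The centralizers of $N_0\ot P^k$ increase to the centralizer of $N_0\ot P^\N$.

(iii) We may assume that $\Phi_j$ comes from $\Ad u_j\circ\Psi$, with a single $\Psi$ and with $u_j$ in the centralizer. Use the isomorphism $\Ad(\sum_ju_j\ot d_j)\circ(\Psi\ot\id_{N_2})$ and apply (i).

(iv) Choose any isomorphism $\Psi:N_0\ot C\to N_1\ot C\cong C$, and apply \eqref{eq.conj} with $\pi'=\Psi|_B$. The map $\Phi$ that comes from $\Ad u\circ\Psi$ satisfies $\pi(1_B)\Phi(x)=\pi(x)$. Hence $\|\Phi(x)\|_2\geq\|\pi(x)\|_2$.
\end{proof}

The \emph{defect} of an admissible map is
\[
\delta_\Phi(x)=\|(1-\Phi^*\Phi)^{1/2}x\|_2=\bigl(\|x\|_2^2-\|\Phi(x)\|_2^2\bigr)^{1/2}.
\]
It is a seminorm dominated by $\|\cdot\|_2$, and it is upper semicontinuous as a function of $\Phi$. Moreover,
\[
\|x-\Phi^*\Phi(x)\|_2\leq\delta_\Phi(x)\qquad\text{and}\qquad\delta_{\Phi'\circ\Phi}(x)\leq\delta_\Phi(x)+\delta_{\Phi'}(\Phi(x)).
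\]
If $\delta_\Phi=0$, equality holds in the Kadison--Schwarz inequality, so $\Phi$ is a $*$-homomorphism. The \emph{trivial map} $x\mapsto\psi_0(x)1$ is admissible by (i).

\subsection{Tilings of amenable groups}

Let $\Sigma$ be a countably infinite amenable group and $K\subset\Sigma$ a finite set. A nonempty finite set $T\subset\Sigma$ is \emph{$(K,\eps)$-invariant} if $gK\subset T$ for at least $(1-\eps)|T|$ elements $g\in T$. We use the quasitiling theorem and the Rokhlin lemma of Ornstein and Weiss \cite{OW87}, see also \cite[Chapter 4]{KL16}, in the following form. For all $K$ and $\eps>0$, there is a finite family $\cT$ of $(K,\eps)$-invariant sets with these two properties.
\begin{enumerate}
\item[(T1)] Every sufficiently invariant finite set $U$ contains disjoint translates $cT$, $T\in\cT$, that cover at least $(1-\eps)|U|$ of its points.
\item[(T2)] For every essentially free probability measure preserving (pmp) action $\Sigma\actson Y$, one can assign to $y\in Y$, measurably and equivariantly, a set of pairs $(c,T)\in\Sigma\times\cT$ such that the tiles $cT$ are disjoint and cover $e$ with probability at least $1-\eps$.
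\end{enumerate}
To pass from the usual $\eps$-disjoint tiles to disjoint ones, one adds to $\cT$ all large subsets of its members. It will be important that $\cT$ does not depend on $Y$.

\section{Isomorphism results for noncommutative Bernoulli actions}\label{section.iso}

Throughout this section, $(P_0,\phi_0)$ and $(P_1,\phi_1)$ are bases with the same group $\Gamma$. We first construct admissible maps of small defect between finite tensor powers. They factor through $M_k\ot C_n$, where the large algebra $M_k$ carries the entropy and the fixed algebra $C_n$ carries the modular group.

\begin{lemma}\label{lem.compress}
Let $(P,\phi)$ be an absorbed type I factor with $\Gamma(P,\phi)\subset\Gamma$, and let $H(\phi)<h<\infty$. Let $\cF\subset P$ be finite and $\eps>0$. There is an $n$ such that, for all large $L$ and all $k\geq e^{hL}$, some $\Phi\in\Adm(P^L,M_k\ot C_n)$ satisfies $\delta_\Phi(a_l)<\eps$ for all $a\in\cF$ and all $l$.
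\end{lemma}

\begin{proof}
Write $P=B(\ell^2(S))$ with $\phi$ diagonal, with weights $p_s$. A word $w\in S^L$ has weight $p(w)=\prod_lp_{w_l}$. We may assume that $\cF=\{e_{st}\mid s,t\in S_0\}$ with $S_0$ finite. Fix $\eta>0$.

The ratios $p_s/p_t$ with $s,t\in S_0$ generate a copy of $\Z^d$ in $\Gamma$. Cut each of its cosets in $\R_{>0}$ into cubes of side length $K$. Call two words equivalent if their weights lie in the same cube. The classes are finite. Consider the words that can leave their class when their $l$-th letter is changed within $S_0$. By symmetry, their total weight does not depend on $l$. Averaging over the $K^d$ translates of the grid shows that, for some $K$ independent of $L$, we can place the grid so that this weight is less than $\eta$. Ratios of weights of equivalent words lie in a finite set $\Delta\subset\Gamma$ that does not depend on $L$.

Fix $h'$ with $H(\phi)<h'<h$. Let $W_1,\dots,W_m$ be the classes that contain a word of weight at least $e^{-h'L}$, and let $\bar p_j$ be the weight of such a word in $W_j$. By the law of large numbers, these classes have total weight greater than $1-\eta$ when $L$ is large. Put $B=\bigoplus_jB(\ell^2(W_j))$. Deleting the matrix units of $a_l$ that do not belong to $B$, we find $a'\in B$ with $\|a'\|_2\leq1$ and $\|a_l-a'\|_2^2\leq2\eta$.

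Let $\nu(q)$ be $q$ times the multiplicity of $q$ as an eigenvalue of the density matrix of $C_n$. The probability measure $\nu$ is a multiplicative convolution of $n$ two-point measures. A binomial distribution with many trials is close in total variation to its translate by one. So for every $\lambda\in\Gamma$, we have $\sum_q|\nu(\lambda q)-\nu(q)|\to0$ as $n\to\infty$. Fix $n$ such that $\nu_0(q)=\min_{\lambda\in\Delta}\nu(\lambda q)$ satisfies $\sum_q\nu_0(q)>1-\eta$.

For every $j$ and every eigenvalue $q$ of $C_n$, take $\lfloor k\bar p_j\nu_0(q)/q\rfloor$ copies of $W_j$. To the word $w$ in such a copy, we want to assign an eigenvector of the density matrix of $M_k\ot C_n$ with eigenvalue $qp(w)/(k\bar p_j)$, all these vectors being orthonormal. For each eigenvalue $q'/k$, the total mass of the requested vectors is at most
\[
\sum_j\sum_{w\in W_j}\nu_0\bigl(q'\bar p_j/p(w)\bigr)\,p(w)\leq\nu(q').
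\]
So the assignment is possible. It defines a $*$-homomorphism $\pi:B\to M_k\ot C_n$. Since ratios of weights are preserved within each copy, $\pi$ intertwines the modular groups. On the $j$-th summand, it multiplies the state by
\[
\sum_q\Bigl\lfloor\frac{k\bar p_j\nu_0(q)}{q}\Bigr\rfloor\frac{q}{k\bar p_j}\in\Bigl[1-\eta-\frac1{k\bar p_j}\,,\,1\Bigr],
\]
because the distinct eigenvalues $q$ have sum at most $1$. Since $k\bar p_j\geq e^{(h-h')L}$, Lemma~\ref{lem.adm}(iv) applies with $c=1-2\eta$ for large $L$. We get $\delta_\Phi(a_l)\leq2\sqrt{2\eta}$, and $\eta$ was arbitrary.
\end{proof}

\begin{lemma}\label{lem.distill}
Let $0<h<H(\phi_1)$, $n\in\N$ and $\eps>0$. For all large $L$ and all $k\leq e^{hL}$, some $\Phi\in\Adm(M_k\ot C_n,P_1^L)$ satisfies $\Phi^*\Phi\geq1-\eps$.
\end{lemma}

\begin{proof}
Since $C_n$ is finite dimensional, the map $\Phi_1:C_n\subset C\cong P_1^\N\to P_1^m$ satisfies $\Phi_1^*\Phi_1\geq1-\eps/2$ for some $m$. Put $L'=L-m$. It suffices to find $\Phi_2\in\Adm(M_k,P_1^{L'})$ with $\Phi_2^*\Phi_2\geq1-\eps/2$, because we can then take $\Phi=\Phi_2\ot\Phi_1$.

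Apply Lemma~\ref{lem.matrix} with some $h'\in(h,H(\phi_1))$. If the units of the resulting algebras do not add up to $1$, add the complementary projection as a $1\times1$ block. Consider words of length $L'$ in the alphabet $\bigsqcup_iS_i$. Call $w$ and $w'$ equivalent if $w'$ is a rearrangement of $w$ and, for each $l$, the letters $w_l$ and $w'_l$ lie in the same $S_i$. The elements $\bigotimes_le_{w_lw'_l}$, for $w,w'$ in a given class, are matrix units in the centralizer of $P_1^{L'}$. If each letter $s$ occurs $n_s$ times in $w$, the class of $w$ has size
\[
\prod_i\frac{(\sum_{s\in S_i}n_s)!}{\prod_{s\in S_i}n_s!}.
\]
By Stirling's formula and the law of large numbers, the classes of size at least $e^{h'L'}$ have total weight tending to $1$. In each such class, of size $D$ say, represent $M_k$ with multiplicity $\lfloor D/k\rfloor$. Since $ke^{-h'L'}\to0$, we get a representation of $M_k$ in the centralizer whose unit has weight tending to $1$. Apply Lemma~\ref{lem.adm}(iv).
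\end{proof}

The next proposition says that, on average over many copies, any admissible map can be imitated by one of small defect.

\begin{proposition}\label{prop.block}
Assume that $H(\phi_0)\leq H(\phi_1)$. Let $\Phi\in\Adm(P_0,P_1)$ and $\eps\in(0,1)$, and let $\cF_i$ be finite subsets of the unit balls of $P_i$. For all large $L$, there is a $\Phi'\in\Adm(P_0^L,P_1^L)$ such that at least $(1-\eps)L$ indices $l$ satisfy
\[
\delta_{\Phi'}(a_l)<\eps\quad\text{and}\quad|\langle\Phi'(a_l),b_l\rangle-\langle\Phi(a),b\rangle|<\eps\qquad\text{for all }a\in\cF_0,\ b\in\cF_1.
\]
\end{proposition}

\begin{proof}
We first find $L_0$ and $\Theta\in\Adm(P_0^{L_0},P_1^{L_0})$ such that $\delta_\Theta(a_l)<\eps$ for all $a\in\cF_0$ and all $l\leq L_1:=\lceil(1-\eps/2)L_0\rceil$.

If $H(\phi_0)<\infty$, put $P=P_0$. Otherwise, the map $P_0\subset P_0\ot C\cong C\to C_m$ has arbitrarily small defect on $\cF_0$ when $m$ is large. In that case, we apply this map in each position, put $P=C_m$ and continue with the image of $\cF_0$. In both cases, the entropy of $P$ is finite and at most $H(\phi_1)$. Choose $h$ larger than this entropy and $h'<H(\phi_1)$ with $(1-\eps/2)h<h'$. For large $L_0$, there is an integer $k$ with $e^{hL_1}\leq k\leq e^{h'L_0}$. Define $\Theta$ by slicing away the last $L_0-L_1$ positions and composing the maps $P^{L_1}\to M_k\ot C_n\to P_1^{L_0}$ given by Lemmas \ref{lem.compress} and \ref{lem.distill}.

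Next put $\Xi=\Phi^{\ot L_0}\circ\Theta^*\in\Adm(P_1^{L_0},P_1^{L_0})$. For $l\leq L_1$, we have
\[
\|\Xi(\Theta(a_l))-\Phi(a)_l\|_2\leq\delta_\Theta(a_l)<\eps.
\]
By Lemma~\ref{lem.adm}(ii), there is a unitary $u$ in the centralizer of some $P_1^{L_0}\ot P_1^{k_0}$ such that
\begin{equation}\label{eq.collision}
|\langle u(\Theta(a_l)\ot1)u^*,b_l\ot1\rangle-\langle\Phi(a),b\rangle|<\eps\qquad\text{for all }l\leq L_1,\ a\in\cF_0,\ b\in\cF_1.
\end{equation}

Divide $L$ positions into $m$ blocks of length $L_0$, one reservoir of length $k_0$, and fewer than $L_0$ remaining positions. Let $u_j$ be the copy of $u$ that acts on the $j$-th block and on the reservoir. Define $\Phi'$ by applying $\Theta$ to each block and the trivial map elsewhere, and then conjugating by $u_m\cdots u_1$. This conjugation is unitary on $L^2$, so it does not change the defect. If $x$ and $y$ are supported in the $j$-th block, they commute with $u_i$ for all $i\neq j$. Therefore
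\[
\langle\Ad(u_m\cdots u_1)(x),y\rangle=\langle u_jxu_j^*,y\rangle.
\]
By \eqref{eq.collision}, the first $L_1$ positions of every block have the required properties. For large $L$, we have $mL_1\geq(1-\eps)L$.
\end{proof}

We will apply these maps along a random tiling. Averaging over the tiling would create a large defect, so the tiling has to be recorded in the output. The following lemma allows us to do this at a negligible cost.

\begin{lemma}\label{lem.marker}
Let $\Sigma$ be a countably infinite group, $\cG\subset P_1^\Sigma$ a finite set and $\eps>0$. There exist an essentially free pmp action $\Sigma\actson Y$, an equivariant state preserving embedding of $L^\infty(Y)$ into the centralizer of $C^\Sigma$, and an equivariant involutive automorphism $\theta$ of $P_1^\Sigma\ot C^\Sigma$ such that
\[
\theta(1\ot L^\infty(Y))\subset P_1^\Sigma\ot1\qquad\text{and}\qquad\|\theta(x\ot1)-x\ot1\|_2<\eps\quad\text{for all }x\in\cG.
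\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem.matrix}, the centralizer of $P_1$ contains a projection $p$ with $t=\phi_1(p)\in(0,1)$. Choose a projection $p'\in C_\omega$ with $\omega(p')=t$, and view $p$ and $p'$ in $P_1\ot C$. The centralizer of $P_1\ot C$ is a factor. So it contains a self-adjoint unitary $s$ that exchanges $p(1-p')$ with $(1-p)p'$ and equals $1$ on the complement of their sum. Then $sp's=p$, and $s$ commutes with $z=p\vee p'$. The state takes the value $\zeta=1-(1-t)^2<1$ on $z$.

Let $D\subset\Sigma$ be a finite set with $gD\neq D$ for all $g\neq e$. There are arbitrarily large such sets: take $D=D_0\cup\{d\}$ with $|D_0|\geq2$ and $d\notin D_0D_0^{-1}D_0$. Indeed, $gD=D$ with $g\neq e$ would force $g\in D_0D_0^{-1}$ and $gd\in D_0$.

For $x\in P_1\ot C$ and $F\subset\Sigma$ finite, write $x_F=\prod_{h\in F}x_h$. Define
\[
m_h=\bigvee_{g\,:\,h\in gD}z_{gD}\qquad\text{and}\qquad u_h=1+m_h(s_h-1).
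\]
The $u_h$ are commuting self-adjoint unitaries in the centralizer, and $u_h$ is supported in $hD^{-1}D$. So $\theta=\prod_h\Ad u_h$ makes sense on finitely supported elements, and extends to an equivariant involutive automorphism.

If $x$ is supported in the finite set $K$, then $\theta(x)=vxv^*$, where $v$ is the product of the $u_h$ with $h\in KD^{-1}D$. We have
\[
\|v-1\|_2\leq2|K|\,|D|^2\bigl(|D|\zeta^{|D|}\bigr)^{1/2}.
\]
So $v\to1$ strongly as $|D|\to\infty$. By density, $\theta(x)\to x$ for every $x$. Fix $D$ large enough for the estimate on $\cG$.

For $h\in gD$, we have $p'_{gD}\leq z_{gD}\leq m_h$. For $h\notin gD$, the unitary $u_h$ commutes with $p'_{gD}$. Hence $\theta(p'_{gD})=s_{gD}\,p'_{gD}\,s_{gD}=p_{gD}$. Let $L^\infty(Y)$ be generated by the projections $p'_{gD}$, $g\in\Sigma$, viewed as random variables. If $g\neq e$, the event $p'_{ghD}\neq p'_{hD}$ has probability at least $t^{|D|}(1-t)$ for every $h$. Infinitely many of these events are independent. So the action on $Y$ is essentially free.
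\end{proof}

\begin{proposition}\label{prop.dense}
Let $\Sigma$ be a countably infinite amenable group and assume that $H(\phi_0)\leq H(\phi_1)$. Denote by $\cJ$ the compact space of equivariant admissible maps $P_0^\Sigma\to P_1^\Sigma$. The $*$-homomorphisms form a dense $G_\delta$ in $\cJ$.
\end{proposition}

\begin{proof}
The sets $\{\Phi\in\cJ\mid\delta_\Phi(a)<\eps\}$ are open. By Baire's theorem, it suffices to prove that they are dense whenever $a$ is finitely supported. Fix $\Phi\in\cJ$, $\eps\in(0,1)$, a finite set $K\subset\Sigma$ containing $e$, and finite subsets $\cF_i$ of the unit balls of $P_i^K$. We construct $\Phi'\in\cJ$ such that
\begin{equation}\label{eq.aim}
\delta_{\Phi'}(a)^2\leq7\eps\quad\text{and}\quad|\langle\Phi'(a),b\rangle-\langle\Phi(a),b\rangle|\leq12\eps\qquad\text{for all }a\in\cF_0,\ b\in\cF_1.
\end{equation}

\textbf{Step 1: maps on large finite sets.} Let $U\subset\Sigma$ be finite and $\Phi_U\in\Adm(P_0^U,P_1^U)$. Call $g\in U$ \emph{good} if $gK\subset U$ and, for all $a\in\cF_0$ and $b\in\cF_1$,
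\[
\delta_{\Phi_U}(\alpha_g(a))<\eps\qquad\text{and}\qquad|\langle\Phi_U(\alpha_g(a)),\alpha_g(b)\rangle-\langle\Phi(a),b\rangle|<\eps.
\]
We claim that for every sufficiently invariant $U$, some $\Phi_U$ has at least $(1-4\eps)|U|$ good points.

Choose $\cT$ for $(K,\eps)$. For $T\in\cT$, restrict $\Phi$ to $P_0^T$ and slice onto $P_1^T$. By equivariance, this admissible map has the coefficient $\langle\Phi(a),b\rangle$ at $(\alpha_g(a),\alpha_g(b))$ whenever $gK\subset T$. Apply Proposition~\ref{prop.block} to it, with the bases $P_i^T$ and the sets $\bigcup_{gK\subset T}\alpha_g(\cF_i)$. We can use the same $L$ for all $T\in\cT$.

Now tile $U$ as in (T1). Discard fewer than $L$ tiles of each shape, and arrange the others in groups of $L$ tiles of equal shape. Since $\Sigma$ is infinite, sufficiently invariant sets are large, so the remaining tiles cover at least $(1-2\eps)|U|$ points. Use the map from Proposition~\ref{prop.block} on each group, and the trivial map elsewhere. The proportion of good points is at least $(1-2\eps)(1-\eps)^2\geq1-4\eps$ when $\eps\leq1/2$; for larger $\eps$ the claim is empty.

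\textbf{Step 2: random tilings.} Choose a finite family $\cU$ of sets to which Step 1 applies and for which (T2) holds, and fix the maps $\Phi_U$, $U\in\cU$. Given a family of disjoint tiles, we define an admissible map $P_0^\Sigma\to P_1^\Sigma$ by applying $\alpha_c\circ\Phi_U\circ\alpha_c^{-1}$ on each tile $cU$, and the trivial map elsewhere. The image of $a\in\cF_0$ depends only on the tiles that meet $K$. So all these images, for all tilings, belong to one finite set $\cG_0\subset P_1^\Sigma$.

Apply Lemma~\ref{lem.marker} to $\cG_0\cup\cF_1$ and $\eps/|\cG_0|$, to get $Y$ and $\theta$. By (T2), every $y\in Y$ gives a tiling, and hence a map $\Phi_y$. Define the equivariant map
\[
\widetilde\Phi:P_0^\Sigma\to P_1^\Sigma\ot L^\infty(Y)\subset P_1^\Sigma\ot C^\Sigma,\qquad\widetilde\Phi(x)(y)=\Phi_y(x).
\]
If we keep only the tiles contained in a given finite set, the corresponding map is admissible by Lemma~\ref{lem.adm}(iii). Taking the limit, $\widetilde\Phi$ is admissible.

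By invariance, the position of $e$ in its tile is uniformly distributed given the shape of that tile. So this position is good with probability at least $1-5\eps$. For $a\in\cF_0$ and $b\in\cF_1$, it follows that
\begin{equation}\label{eq.tilde}
\|\widetilde\Phi(a)\|_2^2\geq\|a\|_2^2-6\eps\qquad\text{and}\qquad|\langle\widetilde\Phi(a),b\ot1\rangle-\langle\Phi(a),b\rangle|\leq11\eps.
\end{equation}

\textbf{Step 3: recording the tiling.} Put $\Phi'=(\id\ot\omega^\Sigma)\circ\theta\circ\widetilde\Phi\in\cJ$. For $a\in\cF_0$, we can write $\widetilde\Phi(a)=\sum_{x\in\cG_0}x\ot d_x$ with projections $d_x\in L^\infty(Y)$. The projections $\theta(1\ot d_x)$ lie in the centralizer of $P_1^\Sigma\ot1$. Therefore $\theta(\widetilde\Phi(a))$ is within $\eps$ of the element $\sum_x(x\ot1)\theta(1\ot d_x)$ of $P_1^\Sigma\ot1$. Hence
\[
\|\Phi'(a)\|_2^2\geq\|\widetilde\Phi(a)\|_2^2-\eps^2.
\]
Also, $\langle\Phi'(a),b\rangle=\langle\widetilde\Phi(a),\theta(b\ot1)\rangle$ is within $\eps$ of $\langle\widetilde\Phi(a),b\ot1\rangle$. Together with \eqref{eq.tilde}, this proves \eqref{eq.aim}.
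\end{proof}

We can now deduce the noncommutative Ornstein theorem.

\begin{theorem}\label{thm.ornstein}
Let $\Lambda$ be a countable group with an infinite amenable subgroup. If two bases satisfy $\Gamma(P_0,\phi_0)=\Gamma(P_1,\phi_1)$ and $H(\phi_0)=H(\phi_1)$, there is a state preserving conjugacy between the actions $\Lambda\actson(P_i,\phi_i)^\Lambda$.
\end{theorem}

\begin{proof}
Let $\Sigma<\Lambda$ be infinite and amenable. The space $\cJ$ is nonempty, since it contains the trivial map. Taking adjoints is a homeomorphism of $\cJ$ onto the analogous space with $P_0$ and $P_1$ interchanged. Applying Proposition~\ref{prop.dense} in both directions, we find $\Phi\in\cJ$ such that $\Phi$ and $\Phi^*$ are state preserving $*$-homomorphisms. Both are isometric on $L^2$, so they are inverse to each other.

Finally, we co-induce as in \cite{St75}. The map $\alpha_c\circ\Phi\circ\alpha_c^{-1}:P_0^{c\Sigma}\to P_1^{c\Sigma}$ depends only on the coset $c\Sigma$. The tensor product of these maps over $\Lambda/\Sigma$ is $\Lambda$-equivariant.
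\end{proof}

\section{Invariant polymatroids and the class $\cE$ of groups}\label{sec.poly}

A subgroup $\Sigma<\Lambda$ is \emph{co-amenable} if, for every finite $K\subset\Lambda$ and $\eps>0$, there is a nonempty finite set $V\subset\Sigma\backslash\Lambda$ with $|VK|\leq(1+\eps)|V|$. This holds for subgroups of finite index, and for normal subgroups with amenable quotient. So $\cE$ contains all amenable groups and all free-by-amenable groups, such as surface groups. Right-angled Artin groups are normally poly-free (see \cite{BKW19}), and hence so are their subgroups. Thus $\cE$ contains all cubulated hyperbolic groups, since these virtually embed in right-angled Artin groups \cite{Ag13}.

A \emph{polymatroid} on a countable set $X$ is an increasing function $r$ from the finite subsets of $X$ to $[0,\infty)$, such that $r(\emptyset)=0$ and
\[
r(F\cup F')+r(F\cap F')\leq r(F)+r(F').
\]
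For finite $F$ and arbitrary $Z\subset X$, put
\[
r(F\mid Z)=\inf\{r(F\cup Z_0)-r(Z_0)\mid Z_0\subset Z\text{ finite}\}.
\]
This quantity decreases with $Z$, and is continuous along increasing unions. The function $r(\,\cdot\mid Z)$ is again a polymatroid, and the chain rule $r(F\cup F'\mid Z)=r(F\mid Z)+r(F'\mid F\cup Z)$ holds. We say that $Z$ \emph{spans} if $r(x\mid Z)=0$ for all $x\in X$. A \emph{basis} is a spanning set $A$ such that $r(F)=\sum_{x\in F}r(x)$ for all finite $F\subset A$.

The aim of this section is the following theorem.

\begin{theorem}\label{thm.basis}
Let $\Lambda\in\cE$ act freely on $X$, preserving a polymatroid $r$. If $A$ is an invariant basis and $B$ is an invariant spanning set, then
\[
\sum_{a\in\Lambda\backslash A}r(a)\leq\sum_{b\in\Lambda\backslash B}r(b).
\]
\end{theorem}

The main task is to divide a polymatroid by a free group. So let $\Sigma$ be a countable free group that acts freely on $X$ and preserves $r$. Put $\overline X=\Sigma\backslash X$. Choosing representatives, we write $X=\Sigma\times\overline X$ and identify $j\in\overline X$ with $(e,j)$.

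Let $J\subset\overline X$ be finite and let $Z\subset J$. For a random total order $\prec$ on $\Sigma\times J$ with $\Sigma$-invariant law, put
\[
\gamma_\prec(J\mid Z)=\sum_{j\in J}\E\,r\bigl(j\bigm|(\Sigma\times Z)\cup\{x\in\Sigma\times J\mid x\prec j\}\bigr).
\]
Let $\gamma(J\mid Z)$ be the infimum over all such orders, and write $\gamma(J)=\gamma(J\mid\emptyset)$. These numbers do not depend on the representatives, and their definition involves no free generating set.

In the next three lemmas, $\Sigma$ is freely generated by $s_1,\dots,s_k$ with $1\leq k<\infty$. We view $\Sigma$ as a tree with edges $\{g,gs_i\}$, and denote by $W_R$ the ball of radius $R$ around $e$. Following Bowen \cite{Bo10a}, for an invariant polymatroid $r'$ and a finite set $N$, we put
\[
\cB(r',N)=\sum_{i=1}^kr'(N\cup s_iN)-(2k-1)r'(N).
\]
We will use the identity
\begin{equation}\label{eq.euler}
\sum_{i=1}^k|W_R\cup s_iW_R|-(2k-1)|W_R|=1,
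\end{equation}
which holds because $\sum_i|W_R\cap s_iW_R|=|W_R|-1$.

\begin{lemma}\label{lem.upper}
Let $r'$ be an invariant polymatroid on $\Sigma\times J$ such that $r'(x\mid F)\leq r(x\mid F)$ for all $x$ and all finite $F$. Then $\limsup_R\cB(r',W_R\times J)\leq\gamma(J)$.
\end{lemma}

\begin{proof}
Fix an invariant random order $\prec$. For a finite set $V\subset\Sigma$ containing $e$, put
\[
c(V)=\sum_{j\in J}\E\,r'\bigl(j\bigm|\{x\in V\times J\mid x\prec j\}\bigr).
\]
This decreases with $V$. The chain rule and invariance give $r'(V\times J)=\sum_{g\in V}c(g^{-1}V)$ for every finite $V$. With $W=W_R$, it follows that
\[
\cB(r',W\times J)=\sum_{\{v,v'\}}c(vW\cup v'W)-(2k-1)\sum_{v\in W}c(vW),
\]
where the first sum runs over the edges that meet $W$. Bound each term of the first sum by $c(vW)$, where $v$ is the endpoint closer to $e$. The vertex $e$ is then used $2k$ times, and every other vertex of $W$ is used $2k-1$ times. So $\cB(r',W_R\times J)\leq c(W_R)$. Finally, $\limsup_Rc(W_R)\leq\gamma_\prec(J)$.
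\end{proof}

\begin{lemma}\label{lem.lower}
If $A=\Sigma\times\overline A$ is a basis, then $\gamma(J)\geq\sum_{a\in J\cap\overline A}r(a)$.
\end{lemma}

\begin{proof}
Put $J_0=J\cap\overline A$ and $r'=r(\,\cdot\mid A\setminus(\Sigma\times J))$. Then $\Sigma\times J_0$ is a basis for $r'$, on which $r'=r$.

We use Bowen's splitting argument. Suppose that $y\notin N$, and that $s_iy\in N$ or $s_i^{-1}y\in N$ for some $i$. Each of the $2k$ numbers $r'(y\mid N\cup s_iN)$ and $r'(s_iy\mid N\cup s_iN)$ is at most $r'(y\mid N)$, and one of them is zero. So $\cB(r',N\cup\{y\})\leq\cB(r',N)$. Adding points in order of increasing word length, we get
\[
\cB(r',W_R\times J)\geq\cB\bigl(r',(W_R\times J)\cup(W_{R'}\times J_0)\bigr)\qquad\text{for all }R'\geq R.
\]
Let $R'\to\infty$. Since $\Sigma\times J_0$ spans, the finitely many points outside $\Sigma\times J_0$ contribute nothing in the limit. By \eqref{eq.euler}, the right hand side tends to $\sum_{a\in J_0}r(a)$. Apply Lemma~\ref{lem.upper}.
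\end{proof}

Let $\xi:\Sigma\to\R$ be the random function with $\xi(e)=0$ whose increments along the edges are independent standard Gaussians. Up to additive constants, its law is invariant. Given $u\in\R^J$ with distinct entries, assign to $(g,j)$ the \emph{time} $\tau(g,j)=\xi(g)+u_j$. Almost surely, all times are distinct. They define an invariant random order $\prec_u$.

\begin{lemma}\label{lem.gauss}
For every such $u$ and every $Z\subset J$, we have $\gamma_{\prec_u}(J\mid Z)=\gamma(J\mid Z)$.
\end{lemma}

\begin{proof}
Replacing $r$ by $r(\,\cdot\mid\Sigma\times Z)$, we may assume that $Z=\emptyset$. Put $X_t=\{x\in\Sigma\times J\mid\tau(x)<t\}$ and
\[
r'(F)=\E\lim_{t\to-\infty}r(F\mid X_t).
\]
The limit does not change when a constant is added to $\xi$. So $r'$ is an invariant polymatroid, and it satisfies the assumption of Lemma~\ref{lem.upper}. It is therefore enough to prove that
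\begin{equation}\label{eq.goal}
\cB(r',W_R\times J)\geq\gamma_{\prec_u}(J)\qquad\text{for all }R\geq1.
\end{equation}

Let $W$ be any finite subtree and put $F=W\times J$. Normalize $\xi$ so that it vanishes at some vertex of $W$. Denote by $\partial W$ the set of edges leaving $W$, and by $\xi_f$ the outward increment along $f\in\partial W$. Increasing $\xi_f$ delays the whole branch behind $f$. So $r(F\mid X_t)$ is an increasing function of $\xi_f$, and the mean of $\xi_f\,r(F\mid X_t)$ over $\xi_f$ alone is nonnegative. Define
\[
I(W,f)=\int_\R\E\bigl[\xi_f\,r(F\mid X_t)\bigr]\,dt\geq0.
\]
Normalizing at another vertex of $W$ translates $t$ by an amount that does not involve $\xi_f$. By Tonelli's theorem, this leaves $I(W,f)$ unchanged. Hence $I(gW,gf)=I(W,f)$. Moreover,
\begin{equation}\label{eq.mono}
I(W,f)\leq I(W',f)\qquad\text{if }W\subset W'\text{ and }f\in\partial W\cap\partial W'.
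\end{equation}
Indeed, $r(W'\times J\mid X_t)-r(F\mid X_t)=r(W'\times J\mid F\cup X_t)$ is again increasing in $\xi_f$.

We claim that
\begin{equation}\label{eq.flow}
r'(W\times J)=|W|\,\gamma_{\prec_u}(J)+\sum_{f\in\partial W}I(W,f).
\end{equation}
Fix all increments except the $\xi_f$, $f\in\partial W$, and write $\E'$ for the mean over the latter. The times $\tau(x)$, $x\in F$, are now fixed. Consider $m(t)=\E'\,r(F\mid X_t)$. Between consecutive times $\tau(x)$, $x\in F$, the quantity $r(F\mid X_t)$ is a fixed bounded function of the variables $t-\xi_f$. So on such an interval, $m$ is the restriction to the diagonal of a Gaussian convolution. It is smooth up to the endpoints, and differentiating the Gaussian density gives
\[
m'(t)=-\sum_{f\in\partial W}\E'\bigl[\xi_f\,r(F\mid X_t)\bigr].
\]
At $t=\tau(x)$, the function $m$ drops by $\E'\,r(x\mid X_{\tau(x)})$, by the chain rule. Finally, $m(t)=0$ for large $t$. Thus $m(-\infty)$ is the sum of these drops and of $-\int m'$. Now average over the other increments. By invariance, the drops contribute $|W|\gamma_{\prec_u}(J)$, and \eqref{eq.flow} follows.

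Take $W=W_R$. The boundary of $W\cup s_iW$ consists of two disjoint parts. The first is the set of edges of $\partial W$ whose direction from $e$ is not $s_i$. The second is the translate by $s_i$ of the set of edges of $\partial W$ whose direction from $e$ is not $s_i^{-1}$. As $i$ varies, every edge of $\partial W$ occurs $2k-1$ times in this way. By \eqref{eq.mono} and translation invariance,
\[
\sum_{i=1}^k\ \sum_{f\in\partial(W\cup s_iW)}I(W\cup s_iW,f)\geq(2k-1)\sum_{f\in\partial W}I(W,f).
\]
Together with \eqref{eq.flow} and \eqref{eq.euler}, this gives \eqref{eq.goal}.
\end{proof}

\begin{proposition}\label{prop.quotient}
Let a countable free group $\Sigma$, of any rank, act freely on $X$ and preserve a polymatroid $r$. There is a polymatroid $\rho$ on $\overline X=\Sigma\backslash X$ with the following properties, where a bar denotes the image in $\overline X$.
\begin{enumerate}
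\item[(i)] $\rho(\bar x\mid\overline Z)\leq r(x\mid Z)$ for all $x\in X$ and $Z\subset X$.
\item[(ii)] If $A$ is an invariant basis for $r$, then $\overline A$ is a basis for $\rho$, and $\rho(\bar a)=r(a)$ for all $a\in A$.
\item[(iii)] Every permutation of $X$ that preserves $r$ and normalizes $\Sigma$ preserves $\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\Sigma$ is nontrivial. For finite sets $Z\subset J\subset\overline X$, put
\[
\rho_J(Z)=\gamma(J)-\gamma(J\mid Z).
\]
We claim that $\rho_J$ is a polymatroid on $J$, that $\rho_J(Z)$ decreases when $J$ grows, and that $\rho_J(j\mid Z)\leq r(j\mid\Sigma\times Z)$.

Assume first that $\Sigma$ has finite rank, and put $\Sigma_t=\{g\mid\xi(g)<t\}$. Fix $j\in J$. We compute $\gamma(J\mid Z)$ with the order $\prec_u$, as allowed by Lemma~\ref{lem.gauss}, and let $u_j\to-\infty$ while the other entries stay fixed. In the terms of index $i\neq j$, the part of $\Sigma\times\{j\}$ on which we condition increases to the whole orbit. So the sum of these terms tends to $\gamma_{\prec_u}(J\mid Z\cup\{j\})$, which equals $\gamma(J\mid Z\cup\{j\})$ by Lemma~\ref{lem.gauss}. Taking the limit of the remaining term, we obtain
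\[
\gamma(J\mid Z)-\gamma(J\mid Z\cup\{j\})=\lim_{t\to-\infty}\E\,r\bigl(j\bigm|(\Sigma\times Z)\cup(\Sigma_0\times\{j\})\cup(\Sigma_t\times J)\bigr).
\]
The right hand side lies between $0$ and $r(j\mid\Sigma\times Z)$, and it decreases with both $Z$ and $J$. This proves the claim in finite rank.

If the rank is infinite, write $\Sigma$ as an increasing union of finitely generated subgroups $\Sigma^n$. Let $\gamma_n(J\mid Z)$ be computed for $\Sigma^n$, with the sets $\Sigma^n\times J$ and $\Sigma^n\times Z$. Restricting an invariant random order to $\Sigma^n\times J$ shows that $\limsup_n\gamma_n\leq\gamma$. Conversely, take a $\Sigma^n$-invariant random order on $\Sigma^n\times J$. Place independent copies of it on the sets $g\Sigma^n\times J$, and order these sets among themselves by independent uniform labels. The result is $\Sigma$-invariant, which shows that $\gamma\leq\gamma_n$. So $\gamma=\lim_n\gamma_n$. The claim and Lemma~\ref{lem.lower} therefore hold in every rank.

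Define $\rho(Z)=\lim_{J\uparrow\overline X}\rho_J(Z)$. This is a polymatroid that satisfies (i). It satisfies (iii) because the definition of $\gamma$ involves no choices.

We prove (ii). By (i), $\overline A$ spans and $\rho(\bar a)\leq r(a)$. Fix finite sets $S\subset\overline A$ and $J_1\supset S$, and let $\eps>0$. Choose a finite set $S_1\subset\overline A$ that contains $J_1\cap\overline A$ and satisfies $\sum_{j\in J_1}r(j\mid\Sigma\times S_1)<\eps$. Put $J=J_1\cup S_1$, so that $\gamma(J\mid S_1)<\eps$. By Lemma~\ref{lem.lower}, we get $\rho_J(S_1)\geq\sum_{a\in S_1}r(a)-\eps$. Since $\rho_J(S_1\setminus S)\leq\sum_{a\in S_1\setminus S}r(a)$, it follows that
\[
\rho_{J_1}(S)\geq\rho_J(S)\geq\sum_{a\in S}r(a)-\eps.
\]
As $J_1$ and $\eps$ are arbitrary, $\rho(S)=\sum_{a\in S}r(a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.basis}]
Let $\Sigma<\Lambda$ be co-amenable and normally poly-free, with chain $\{e\}=\Sigma_0<\dots<\Sigma_m=\Sigma$. Apply Proposition~\ref{prop.quotient} to $\Sigma_1$. By (iii), the resulting polymatroid is invariant under $\Sigma/\Sigma_1$, which acts freely on $\Sigma_1\backslash X$. So we can apply the proposition to $\Sigma_2/\Sigma_1$, and so on. After $m$ steps, we have a polymatroid $\rho$ on $\Sigma\backslash X$ that satisfies (i), and satisfies (ii) for the basis $A$.

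Let $A_0\subset A$ be a finite set of points in distinct $\Lambda$-orbits, and let $\eps>0$. Since $B$ spans, there are a finite set $B_0\subset B$ of points in distinct $\Lambda$-orbits and a finite set $K\subset\Lambda$ such that $\sum_{a\in A_0}r(a\mid KB_0)<\eps$. Choose a nonempty finite set $V\subset\Sigma\backslash\Lambda$ with $|VK|\leq(1+\eps)|V|$. We view $VA_0$ and $VKB_0$ as subsets of $\Sigma\backslash X$. By (i) and (ii),
\[
|V|\sum_{a\in A_0}r(a)=\rho(VA_0)\leq\rho(VKB_0)+\rho(VA_0\mid VKB_0)\leq|VK|\sum_{b\in B_0}r(b)+\eps|V|.
\]
Divide by $|V|$, let $\eps\to0$, and take the supremum over $A_0$.
\end{proof}

\section{A non-isomorphism result for noncommutative Bernoulli actions}\label{section.noniso}

\begin{theorem}\label{thm.kolmogorov}
Let $\Lambda\in\cE$ be infinite and let $(P_0,\phi_0)$, $(P_1,\phi_1)$ be bases. If the actions $\Lambda\actson(P_i,\phi_i)^\Lambda$ are conjugate, then $\Gamma(P_0,\phi_0)=\Gamma(P_1,\phi_1)$ and $H(\phi_0)=H(\phi_1)$.
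\end{theorem}

\begin{proof}
A Bernoulli action is mixing, so the product state is its only invariant normal state. The conjugacy thus preserves the states, and we identify both systems with a single $\Lambda\actson(M,\varphi)$. The point spectrum of $\Delta_\varphi$ equals both groups $\Gamma(P_i,\phi_i)$, so these coincide. By symmetry, it remains to prove that $H(\phi_0)\leq H(\phi_1)$, and we may assume that $H(\phi_1)<\infty$.

An infinite group in $\cE$ either is amenable or contains $\Z$. So if $H(\phi_0)=\infty$, Theorem~\ref{thm.ornstein} allows us to replace $P_0$ by the model $C$, which is an infinite tensor product of matrix algebras. In all cases, we obtain two equivariant decompositions
\[
(M,\varphi)=\bigotimes_{x\in A}(Q_x,\varphi|_{Q_x})=\bigotimes_{x\in B}(Q_x,\varphi|_{Q_x})
\]
into type I factors of finite entropy, indexed by free $\Lambda$-sets. Here $B=\Lambda$, while $A=\Lambda$ or $A=\Lambda\times\N$. The entropies of the $Q_x$ add up to $H(\phi_0)$ over $\Lambda\backslash A$, and to $H(\phi_1)$ over $\Lambda\backslash B$.

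Represent $M$ on $L^2(M,\varphi)$, with cyclic vector $\Omega$ and modular conjugation $J$. Put $X=A\sqcup B$, and define
\[
\cQ_x=Q_x\quad\text{for }x\in A,\qquad\cQ_x=JQ_xJ\quad\text{for }x\in B.
\]
These type I factors commute with each other. For finite $F\subset X$, they generate a type I factor $\cQ_F\cong\bigotimes_{x\in F}\cQ_x$. Let $S(F)$ be the von Neumann entropy of the vector state of $\Omega$ on $\cQ_F$. It is finite, by subadditivity. Define
\[
r(F)=\frac12\Bigl(S(F)+\sum_{x\in F}S(x)\Bigr).
\]
This function is submodular by strong subadditivity \cite{LR73}. It is increasing by the Araki--Lieb inequality $S(F\cup\{x\})\geq S(F)-S(x)$. It is $\Lambda$-invariant, because the canonical unitary implementation of the action fixes $\Omega$ and commutes with $J$. If $F\subset A$ or $F\subset B$, the state is a product state and $r(F)=\sum_{x\in F}S(x)$.

We prove that $A$ spans. Let $x\in B$, and let $F\subset A$ be finite. Then
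\[
r(x\mid F)=S(x)-\tfrac12I(x:F),\qquad\text{where }I(x:F)=S(x)+S(F)-S(F\cup\{x\}).
\]
Since $\cQ_x$ is a type I factor that commutes with $M$, we have $\cQ_x\vee M\cong\cQ_x\mathbin{\overline\otimes}M$. On this algebra, consider the vector state of $\Omega$ and the product of its two marginals. The number $I(x:F)$ is the relative entropy of the restrictions of these two normal states to $\cQ_x\ot\cQ_F$.

By the martingale convergence and the monotonicity of relative entropy \cite[Chapter 5]{OP93}, the limit of $I(x:F)$ as $F\uparrow A$ is at least the relative entropy of their restrictions to $JQ_xJ\vee Q_x$. Since $Q_x$ is a tensor factor of $(M,\varphi)$, the latter algebra is $B(L^2(Q_x))\ot1$, and the vector state is pure on it. So this relative entropy equals $2S(x)$. We conclude that $r(x\mid A)=0$.

The same argument, with $JMJ$ in place of $M$, shows that $B$ spans. So $A$ and $B$ are invariant bases, and Theorem~\ref{thm.basis} gives $H(\phi_0)\leq H(\phi_1)$.
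\end{proof}

\section{Proofs of theorems \ref{thm.A}, \ref{thm.B} and \ref{thm.C}}

\begin{proof}[Proof of Theorem~\ref{thm.C}]
Combine Theorems \ref{thm.ornstein} and \ref{thm.kolmogorov}, recalling that every infinite group in $\cE$ has an infinite amenable subgroup.
\end{proof}

For the crossed products, we use the following rigidity theorem.

\begin{theorem}[{\cite[Theorem 6.1]{VV15}}]\label{thm.VV}
Let $(P_i,\phi_i)$ be bases and let $\Lambda_i$ be icc groups in $\cC$. Assume that the factors $P_i^{\Lambda_i}\rtimes\Lambda_i$ are isomorphic. Then $\Lambda_0\cong\Lambda_1$ and $\Gamma(P_0,\phi_0)=\Gamma(P_1,\phi_1)$. If $\Lambda_0$ is a direct product of two icc groups in $\cC$, then the two Bernoulli actions are moreover conjugate, modulo an isomorphism of the groups.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm.A} and \ref{thm.B}]
Composing a Bernoulli action with a group isomorphism gives the Bernoulli action with the same base. So whenever $\Lambda_0\cong\Lambda_1$, we may identify the two groups.

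In both theorems, the groups have an infinite amenable subgroup. If the listed invariants agree, Theorem~\ref{thm.ornstein} gives a conjugacy of the actions, and hence an isomorphism of the crossed products.

Conversely, assume that the crossed products are isomorphic. In Theorem~\ref{thm.B}, the conclusion is part of Theorem~\ref{thm.VV}. In Theorem~\ref{thm.A}, the groups $\Lambda_i$ are icc and belong to $\cE$. They also belong to $\cC$, by \cite[Proposition 4.6]{VV15}. By Theorem~\ref{thm.VV}, the groups are isomorphic and the actions are conjugate. Theorem~\ref{thm.kolmogorov} then gives $\Gamma(P_0,\phi_0)=\Gamma(P_1,\phi_1)$ and $H(\phi_0)=H(\phi_1)$.
\end{proof}

\begin{thebibliography}{BHORS13}
\small

\bibitem[AD06]{AD06} C. Anantharaman-Delaroche, On ergodic theorems for free group actions on noncommutative spaces. \emph{Probab. Theory Related Fields} 135 (2006).

\bibitem[Ag13]{Ag13} I. Agol, The virtual Haken conjecture. \emph{Doc. Math.} 18 (2013).

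\bibitem[AMR18]{AMR18} A. Alpeev, T. Meyerovitch and S. Ryu, Predictability, topological entropy and invariant random orders. arXiv:1812.10833.

\bibitem[BHORS13]{BHORS13} F. Brand\~ao, M. Horodecki, J. Oppenheim, J. Renes and R. Spekkens, Resource theory of quantum states out of thermal equilibrium. \emph{Phys. Rev. Lett.} 111 (2013).

\bibitem[BKW19]{BKW19} B. Br\"uck, D. Kielak and X. Wu, The Farrell--Jones Conjecture for normally poly-free groups. arXiv:1906.01360.

\bibitem[Bo10a]{Bo10a} L. Bowen, A measure-conjugacy invariant for free group actions. \emph{Ann. of Math.} 171 (2010).

\bibitem[Bo10b]{Bo10b} L. Bowen, Measure conjugacy invariants for actions of countable sofic groups. \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem[BR77]{BR77} R. Burton and A. Rothstein, Isomorphism theorems in ergodic theory. Technical report, Oregon State University, 1977.

\bibitem[CNT87]{CNT87} A. Connes, H. Narnhofer and W. Thirring, Dynamical entropy of C$^*$ algebras and von Neumann algebras. \emph{Comm. Math. Phys.} 112 (1987).

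\bibitem[Co74]{Co74} A. Connes, Almost periodic states and factors of type $\mathrm{III}_1$. \emph{J. Funct. Anal.} 16 (1974).

\bibitem[CS75]{CS75} A. Connes and E. St{\o}rmer, Entropy for automorphisms of $\mathrm{II}_1$ von Neumann algebras. \emph{Acta Math.} 134 (1975).

\bibitem[El72]{El72} P. Elias, The efficient construction of an unbiased random sequence. \emph{Ann. Math. Statist.} 43 (1972).

\bibitem[Ki75]{Ki75} J. C. Kieffer, A generalized Shannon--McMillan theorem for the action of an amenable group on a probability space. \emph{Ann. Probab.} 3 (1975).

\bibitem[KL16]{KL16} D. Kerr and H. Li, \emph{Ergodic theory: independence and dichotomies.} Springer, 2016.

\bibitem[KRU11]{KRU11} S. Kudekar, T. Richardson and R. Urbanke, Threshold saturation via spatial coupling: why convolutional LDPC ensembles perform so well over the BEC. \emph{IEEE Trans. Inform. Theory} 57 (2011).

\bibitem[KS79]{KS79} M. Keane and M. Smorodinsky, Bernoulli schemes of the same entropy are finitarily isomorphic. \emph{Ann. of Math.} 109 (1979).

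\bibitem[LR73]{LR73} E. H. Lieb and M. B. Ruskai, Proof of the strong subadditivity of quantum-mechanical entropy. \emph{J. Math. Phys.} 14 (1973).

\bibitem[NP26]{NP26} R. Nicoara and S. Popa, Connes--St{\o}rmer Bernoulli shifts of same entropy are isomorphic. arXiv:2612.17299.

\bibitem[OP93]{OP93} M. Ohya and D. Petz, \emph{Quantum entropy and its use.} Springer, 1993.

\bibitem[Or70]{Or70} D. Ornstein, Bernoulli shifts with the same entropy are isomorphic. \emph{Adv. Math.} 4 (1970).

\bibitem[OW87]{OW87} D. Ornstein and B. Weiss, Entropy and isomorphism theorems for actions of amenable groups. \emph{J. Analyse Math.} 48 (1987).

\bibitem[RWW22]{RWW22} D. Ranard, M. Walter and F. Witteveen, A converse to Lieb--Robinson bounds in one dimension using index theory. \emph{Ann. Henri Poincar\'e} 23 (2022). arXiv:2012.00741.

\bibitem[Se16]{Se16} B. Seward, Weak containment and Rokhlin entropy. arXiv:1602.06680.

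\bibitem[Se18]{Se18} B. Seward, Bernoulli shifts with bases of equal entropy are isomorphic. arXiv:1805.08279.

\bibitem[St75]{St75} A. M. Stepin, Bernoulli shifts on groups. \emph{Dokl. Akad. Nauk SSSR} 223 (1975).

\bibitem[Ve15]{Ve15} P. Verraedt, Bernoulli crossed products without almost periodic weights. arXiv:1508.07417.

\bibitem[VV15]{VV15} S. Vaes and P. Verraedt, Classification of type III Bernoulli crossed products. \emph{Adv. Math.} 281 (2015). arXiv:1408.6414.

\end{thebibliography}
\end{document}
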